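# Non-uniqueness of invariant measures for stochastic 2D-Navier-Stokes equations with monochromatic noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this article we study the stochastic 2D-Navier-Stokes equations on the torus with an additive noise whose wave vectors all have the same length. We show that the invariant measure is unique for every viscosity if and only if this length is one. For every other length and all small viscosities, the Gaussian invariant measure on the forced modes coexists with a second ergodic invariant measure. This settles one of the two degenerate cases left open by the ergodicity theorem of Hairer and Mattingly. Earlier proofs of such a transition concern finite-dimensional models, whereas we treat the untruncated equations. In the last section we also show that a single forced mode yields uncountably many ergodic invariant measures and that, for shear forcing, a fixed fraction of the energy can sit above the forcing scale as the viscosity vanishes.

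## 1 Introduction

Hairer & Mattingly [9, Theorem 2.1] proved that a very degenerate noise suffices to make a two-dimensional viscous fluid ergodic. They considered the vorticity equation

$$
d\omega_t=\big(\nu\Delta\omega_t+B(\omega_t,\omega_t)\big)\,dt+\sum_{k\in\mathcal Z}\sigma_kf_k\,d\beta^k_t \tag{1.1}
$$

on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. Here $B$ is the transport nonlinearity, $(f_k)$ is the real Fourier basis (see Section 1.1), and the $\beta^k$ are independent Brownian motions. For a finite symmetric set $\mathcal Z$ they obtained a unique invariant measure for every $\nu>0$ provided that

* (A1) $\mathcal Z$ contains two vectors of different length, and
* (A2) $\mathcal Z$ generates the group $\mathbb Z^2$.

If (A1) fails, we call the noise *monochromatic*. The nonlinearity then vanishes on the span of the forced modes, so (1.1) has a Gaussian invariant measure on this span, the *laminar measure*. For large $\nu$ there is no other invariant measure; see Mattingly [18]. Whether further invariant measures appear for small $\nu$ when (A1) or (A2) fails is the open problem which motivates Coti Zelati & Hairer [7]. We know of no earlier result that gives non-uniqueness for (1.1) with any choice of $\mathcal Z$. The main contribution of this article is the equivalence

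$$
\text{(1.1) is uniquely ergodic for all }\nu>0\quad\Longleftrightarrow\quad\forall k\in\mathcal Z\colon |k|=1
$$

for every monochromatic noise.

The main obstacle is a lack of compactness. Whether the forced subspace repels nearby solutions depends on the direction of a small perturbation. In infinite dimensions this direction may drift to high frequencies, where the perturbation is dissipated arbitrarily fast.

We remove this obstacle with a penalization resembling the one on which Hutzenthaler & Link [13, Sections 3.5 and 4.3], following Ishii [14], base their theory of the Kolmogorov backward equation. One subtracts $\delta$ times the square of a stronger norm. Acting on the subtracted term, the Laplacian produces a coercive term, which confines the analysis to compact sets and permits passing to limits. In [13] one lets $\delta\to0$ and obtains a comparison principle for viscosity solutions. Here we penalize the kinetic energy by the enstrophy and freeze $\delta=1/\lambda$, where $\sqrt\lambda$ is the length of the forced wave vectors. For $Q(\omega)=\lambda\|\omega\|_{-1}^2-\|\omega\|^2$, the Kolmogorov operator $\mathcal L$ of (1.1) then satisfies

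$$
\mathcal L\log Q=2\nu\,(D/Q-\lambda)\qquad\text{on }\{Q>0\},
$$

where $D$ is comparable to the squared $H^1$-norm of the perturbation. This makes the directions tight, uniformly in time and in $\nu$. The following theorem collects our results.

**Theorem 1.1.** *Let $\lambda\in\mathbb N$, let $\mathcal Z\subseteq\{k\in\mathbb Z^2\colon|k|^2=\lambda\}$ be non-empty, and let $\sigma_k\in(0,\infty)$, $k\in\mathcal Z$. Then the following holds.*

*(i) If $\lambda=1$, then for every $\nu>0$ the laminar measure is the only invariant measure of (1.1).*

*(ii) If $\lambda>1$, then for all sufficiently small $\nu>0$ there exists an ergodic invariant measure of (1.1) which is concentrated on $\{Q>0\}$. It is singular with respect to the laminar measure.*

*(iii) If $\lambda>1$ and $\mathcal Z$ has exactly one element, then for all sufficiently small $\nu>0$ there exist uncountably many ergodic invariant measures of (1.1).*

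*(iv) If $j,m\in\mathbb N$ satisfy $m/2<j<m$ and $\mathcal Z\subseteq\{(0,m),(0,-m)\}$, then there exists $c>0$ such that for all sufficiently small $\nu>0$ there exists an ergodic invariant measure $\mu$ of (1.1) with*

$$
\int|\hat\omega(j,0)|^2\,\mu(d\omega)\ge c\int\|\omega\|^2\,\mu(d\omega).
$$

Theorem 1.1 is a consequence of Corollary 5.1 and Corollary 5.2 (with $R\leftarrow\nu^{-3/2}$). Item (i) is the argument of Marchioro [17] and is included to complete the classification. Our viscosity threshold is not explicit. The remaining degenerate case, in which (A1) holds and (A2) fails, is not treated here.

For a deterministic time-independent force the phenomenon is classical. Meshalkin & Sinai [19] proved the instability of sinusoidal shear flows and Yudovich [22] constructed secondary flows. The form $Q$ is also well known in that context; see [17] and Constantin, Foias & Manley [6]. These results do not apply to (1.1), where the laminar flow keeps changing its amplitude, sign and shape.

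Two lines of work come closest to the stochastic problem. The first proves the transition in finite dimensions. Coti Zelati & Hairer [7] show that the Lorenz system with noise in its third component acquires a second ergodic invariant measure at large noise strength. Bedrossian, Blumenthal & Punshon-Smith [3] obtain such a result for a degenerately forced Lorenz-96 system with small damping. Both works deduce it from a positive transverse Lyapunov exponent, a principle found in Baxendale [1] and Benaïm [4].

The second line addresses the compactness of directions in infinite dimensions. Hairer & Rosati [11] treat linear SPDEs, and Hairer, Punshon-Smith, Rosati & Yoo [10] treat linear equations driven by a stochastic Navier-Stokes flow. They need non-degeneracy of the noise, and they bound the Lyapunov exponent from below without showing that it is positive.

### 1.1 Notation

We write $e_p(x)=e^{ip\cdot x}$ and denote the Fourier coefficients of $f$ by $\hat f(p)$. For $s\in\mathbb R$ we denote by $H_s$ the space of real mean-zero distributions on $\mathbb T^2$ with $\|f\|_s^2=\sum_{p\ne0}|p|^{2s}|\hat f(p)|^2<\infty$. We put $H=H_0$, $\|\cdot\|=\|\cdot\|_0$, and $\langle f,g\rangle=\sum_p\hat f(p)\overline{\hat g(p)}$. A subscript $\mathbb C$ denotes complexification.

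We set $f_k(x)=\sin(k\cdot x)$ if $k_2>0$ or $k_2=0<k_1$, and $f_k(x)=\cos(k\cdot x)$ otherwise. Furthermore, $k\times p=k_1p_2-k_2p_1$, $k^\perp=(-k_2,k_1)$, and

$$
\{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g,\qquad B(f,g)=\{(-\Delta)^{-1}f,g\}.
$$

Invariant measures are Borel probability measures. The constants $c,C\in(0,\infty)$ may change from line to line. They depend only on the noise and on their subscripts, and never on the parameter $R$ introduced below.

## 2 The penalized energy

In this section we reduce the construction of a second invariant measure to a property of the linearized equation (Proposition 2.6). The passage to polar coordinates follows [1, 4]. The penalization supplies the compactness that this passage requires.

### 2.1 Setting

**Setting 2.1.** Let $\lambda$, $\mathcal Z$, $(\sigma_k)$ be as in Theorem 1.1, let $W_t=\sum_{k\in\mathcal Z}\sigma_kf_k\beta^k_t$, let $b=\mathbb E\|W_1\|^2$, and let $\Gamma\supseteq\mathcal Z$ be a subgroup of $\mathbb Z^2$ such that

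$$
\forall q\in\Gamma\text{ with }0<|q|^2<\lambda\ \ \exists k\in\mathcal Z\colon\ k\times q\neq0. \tag{2.1}
$$

Let $H_\Gamma\subseteq H$ consist of the functions with Fourier support in $\Gamma$, let $K=H_\Gamma\cap\ker(\Delta+\lambda)$, let $V$ be the orthogonal complement of $K$ in $H_\Gamma$, and let $E=\operatorname{span}\{f_k\colon k\in\mathcal Z\}\subseteq K$. Let $\Pi$ and $\Pi_+$ be the Fourier projections onto the modes with $|p|^2\ne\lambda$ and with $|p|^2<\lambda$, respectively. Let

$$
J=\lambda(-\Delta)^{-1}-1,\qquad Q(f,g)=\langle Jf,g\rangle,\qquad Q(f)=Q(f,f),\qquad D(f)=\|Jf\|_1^2,
$$

and let $\mathcal C=\{\omega\in H_\Gamma\colon Q(\omega)>0\}$. For $R\in(0,\infty)$ we consider

$$
d\omega_t=\big(\Delta\omega_t+R\,B(\omega_t,\omega_t)\big)\,dt+dW_t. \tag{2.2}
$$

If $\omega$ solves (1.1), then $t\mapsto\sqrt\nu\,\omega_{t/\nu}$ solves (2.2) with $R=\nu^{-3/2}$ and rescaled Brownian motions. We use the following standard facts; see, e.g., Kuksin & Shirikyan [15, Chapter 2].

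* **(F1)** For every continuous noise path and every $\omega_0\in H$ there is a unique solution of (2.2) in $C([0,\infty),H)\cap L^2_{\rm loc}([0,\infty),H_1)$. It depends continuously on $\omega_0$, locally uniformly in time, and $\mathbb E\|\omega_t\|^2\le\|\omega_0\|^2+b$.
* **(F2)** Every invariant measure $\mu$ of (2.2) satisfies $\int\|\omega\|^2d\mu=b/(2\lambda)$ and $\int\|\omega\|^4d\mu\le C$.

The space $H_\Gamma$ is the fixed space of a group of translations which fix the noise. By uniqueness it is therefore invariant under (2.2). Integration by parts and the Sobolev embedding give

$$
\begin{gathered}
\|B(f,g)\|_{-1}\le C\|f\|\|g\|_1,\qquad \|B(f,g)\|_{-3}\le C\|f\|\|g\|,\\
\langle B(f,g),g\rangle=0,\qquad\langle B(g,g),Jg\rangle=0.
\end{gathered} \tag{2.3}
$$

The operator $J$ vanishes on $K$ and is boundedly invertible on $V$. Comparing Fourier multipliers, we obtain for $z\in V_{\mathbb C}$ that

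$$
\|z\|_1^2\le C\,D(z),\qquad Q(z)\le C\|\Pi_+z\|^2-c\|z\|^2, \tag{2.4}
$$

and, if $\|z\|_1<\infty$, that

$$
Q(\Delta z,z)=D(z)-\lambda Q(z). \tag{2.5}
$$

For $\xi\in K$ we have $B(\xi,\xi)=\lambda^{-1}\{\xi,\xi\}=0$. On $K$, equation (2.2) thus reduces to

$$
d\xi_t=-\lambda\xi_t\,dt+dW_t. \tag{2.6}
$$

Its unique invariant measure $\mu_{\rm lam}$ is a non-degenerate Gaussian measure on $E$. For $\xi\in K$ and $z\in V$ put

$$
T_\xi z=\Pi\{\xi,z\},\qquad L_\xi z=\Pi\big(B(\xi,z)+B(z,\xi)\big)=-\lambda^{-1}T_\xi Jz .
$$

For $z\in V$ and $z'\in V\cap H_1$ these operators satisfy

$$
\|L_\xi z\|_{-1}\le C\|\xi\|\|z\|,\qquad|\langle L_\xi z',z'\rangle|\le C\|\xi\|\|z'\|^2,\qquad Q(L_\xi z,z')=-Q(z,L_\xi z'). \tag{2.7}
$$

For a locally bounded measurable path $\gamma$ in $K$ we denote by $y_t=\Phi^\gamma_tz$ the variational solution of $\dot y=\Delta y+RL_{\gamma_t}y$ with $y_0=z\in V$. By (2.7), two such solutions satisfy

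$$
\tfrac d{dt}\|y-y'\|^2\le CR\|\gamma\|\|y-y'\|^2+CR^2\|\gamma-\gamma'\|^2\|y'\|^2 .
$$

Hence $\Phi^\gamma_tz$ is continuous in $\gamma$ with respect to the norm of $L^2([0,t],K)$.

### 2.2 A balance law

The next lemma shows that neither the noise nor the nonlinearity acts on $Q$.

**Lemma 2.2 (Balance of the penalized energy).** *Assume Setting 2.1 and let $y$ be either a solution of (2.2) in $H_\Gamma$ or of the form $y_t=\Phi^\gamma_tz$. Then $t\mapsto Q(y_t)$ is locally absolutely continuous and*

$$
\tfrac d{dt}Q(y_t)=2D(y_t)-2\lambda Q(y_t).
$$

*In particular, $t\mapsto e^{2\lambda t}Q(y_t)$ is non-decreasing.*

*Proof.* In both cases $\Pi y\in L^2_{\rm loc}(H_1)$ has a time derivative in $L^2_{\rm loc}(H_{-1})$, because $\Pi W=0$. Since $J\Pi=J$, we get $\frac d{dt}Q(y)=2\langle\frac d{dt}\Pi y,Jy\rangle$. The terms with the factor $R$ vanish by (2.3) and (2.7), respectively. The remaining term is given by (2.5). ∎

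### 2.3 The process of directions

Let $\mathcal X=K\times[0,\infty)\times\{\theta\in V\colon Q(\theta)=1\}$. For $(\xi,r,\theta)\in\mathcal X$ let $\omega$ solve (2.2) with $\omega_0=\xi+r\theta$, put $\xi_t=(1-\Pi)\omega_t$, and let $y$ solve the linear equation

$$
\dot y=\Delta y+R\,\Pi\big(B(\omega_t,y)+B(y,\xi_t)\big),\qquad y_0=\theta. \tag{2.8}
$$

The function $\Pi\omega$ solves the same equation, so $\Pi\omega_t=ry_t$. If $r=0$, then $(\xi_t)$ solves (2.6) and $y_t=\Phi_t^{\xi_\cdot}\theta$. For all $r\ge0$ we may thus apply Lemma 2.2, which gives $Q(y_t)\ge e^{-2\lambda t}$. We define $r_t=r\,Q(y_t)^{1/2}$ and $\theta_t=Q(y_t)^{-1/2}y_t$. Then $\omega_t=\xi_t+r_t\theta_t$ and

$$
\log Q(y_t)=2\int_0^t\big(D(\theta_s)-\lambda\big)\,ds. \tag{2.9}
$$

**Lemma 2.3 (Properties of the lifted process).** *Assume Setting 2.1. Then $(\xi_t,r_t,\theta_t)$ is a Feller Markov process on $\mathcal X$ which leaves the sets $\{r=0\}$ and $\{r>0\}$ invariant. Every invariant measure $\rho$ which is concentrated on $\{r>0\}$ satisfies $\int D(\theta)\,d\rho=\lambda$.*

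*Proof.* The Markov property follows from uniqueness and from the linearity of (2.8). The invariance of the two sets is clear from the definition of $r_t$. By (2.3), two solutions of (2.8) satisfy

$$
\tfrac d{dt}\|y-y'\|^2\le CR\|\omega\|\|y-y'\|^2+CR^2\|\omega-\omega'\|^2\|y'\|_1^2 .
$$

Together with (F1) and $Q(y_t)\ge e^{-2\lambda t}$, this shows that $(\xi_t,r_t,\theta_t)$ depends pathwise continuously on its initial value, also at $r=0$. This proves the Feller property.

Now start the process from $\rho$. By Birkhoff's theorem for non-negative functions, $\frac1t\int_0^tD(\theta_s)ds$ converges almost surely to a $[0,\infty]$-valued limit with mean $\int D\,d\rho$. By (2.9) this average equals $\lambda+\frac1t(\log r_t-\log r_0)$, which tends to $\lambda$ in probability by stationarity. ∎

**Definition 2.4 (Slow vectors).** For $\xi\in E$ let $\xi_\cdot$ be the solution of (2.6) started at $\xi$. We denote by $\mathcal N_R(\xi)$ the linear space of all $z\in V$ such that almost surely

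$$
\int_0^\infty e^{-t}\|\Phi^{\xi_\cdot}_tz\|^2\,dt<\infty .
$$

**Lemma 2.5 (Boundary measures yield slow vectors).** *Assume Setting 2.1 and let $\rho$ be an invariant measure of the lifted process with $\rho(r=0)=1$ and $\int D(\theta)\,d\rho\le\lambda$. Then there exists $\xi\in E$ with $\mathcal N_R(\xi)\cap\mathcal C\ne\emptyset$.*

*Proof.* Passing to a suitable ergodic component, we may assume that $\rho$ is ergodic. Its first marginal is $\mu_{\rm lam}$. Birkhoff's theorem yields an initial point $(\xi,0,\theta)$ with $\xi\in E$ for which almost surely $\lim_{t\to\infty}\frac1t\int_0^tD(\theta_s)ds\le\lambda$. By (2.9) we have $\sup_te^{-t/2}Q(y_t)<\infty$ almost surely, and by (2.4) we have $\|y_t\|^2\le CQ(y_t)D(\theta_t)$. Since $\int_0^\infty e^{-t/2}D(\theta_t)dt<\infty$ almost surely, it follows that $\theta\in\mathcal N_R(\xi)$. ∎

**Proposition 2.6 (Invariant measures in the cone).** *Assume Setting 2.1, assume that $\mathcal N_R(\xi)\cap\mathcal C=\emptyset$ for all $\xi\in E$, and let $\omega_0\in\mathcal C$. Then the measures $\frac1t\int_0^t\operatorname{Law}(\omega_s)\,ds$, $t\ge1$, are tight. Each of their limit points as $t\to\infty$ is an invariant measure of (2.2) which is concentrated on $\mathcal C$.*

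*Proof.* Write $\omega_0=\xi+r\theta$ with $(\xi,r,\theta)\in\mathcal X$ and $r>0$, and let $\rho_t=\frac1t\int_0^t\operatorname{Law}(\xi_s,r_s,\theta_s)ds$. By (F1), the integrals $\int(\|\xi\|^2+r^2)\,d\rho_t$ are bounded. By (2.9), Jensen's inequality and (F1),

$$
\int D(\theta)\,d\rho_t\le\lambda+\frac1{2t}\log\frac{\lambda(\|\omega_0\|^2+b)}{Q(\omega_0)} .
$$

The function $\|\xi\|^2+r^2+D(\theta)$ has compact sublevel sets in $\mathcal X$ by (2.4). Hence $(\rho_t)_{t\ge1}$ is tight. By the Krylov-Bogoliubov argument and lower semicontinuity, every limit point $\rho$ as $t\to\infty$ is invariant and satisfies $\int D\,d\rho\le\lambda$.

The restrictions of $\rho$ to $\{r=0\}$ and to $\{r>0\}$ are invariant as well. Lemma 2.3 gives $\int_{\{r>0\}}D\,d\rho=\lambda\rho(r>0)$, and hence $\int_{\{r=0\}}D\,d\rho\le\lambda\rho(r=0)$. If $\rho(r=0)$ were positive, Lemma 2.5 would contradict the assumption. So $\rho(r=0)=0$. Taking images under the continuous map $(\xi,r,\theta)\mapsto\xi+r\theta$ proves Proposition 2.6. ∎

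## 3 Instability of the linearized Euler operator

The main result of this section is Proposition 3.5. It provides eigenvalues of $L_\xi$ off the imaginary axis for an open set of $\xi$. For shear flows, the relation between unstable eigenvalues and the signature of $Q$ is known; see Lin & Xu [16]. We give a short proof which also covers nearby flows and invariant subspaces.

### 3.1 Operators in an indefinite metric

We regard $T_\xi$ and $L_\xi$ as operators in $V_{\mathbb C}$ with their maximal domains, e.g., $\operatorname{dom}L_\xi=\{z\in V_{\mathbb C}\colon L_\xi z\in V_{\mathbb C}\}$. We fix a Lipschitz function $\zeta\colon[0,\infty)\to[0,1]$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$.

**Lemma 3.1 (Skew-adjointness).** *Assume Setting 2.1 and let $\xi\in K$. Then $T_\xi$ and $JL_\xi$ are skew-adjoint, and the trigonometric polynomials in $V_{\mathbb C}$ form a core for $T_\xi$ and for $L_\xi$. If $L_\xi z=\kappa z$ with $z\in V_{\mathbb C}$ and $\operatorname{Re}\kappa\ne0$, then $Q(z)=0$.*

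*Proof.* Let $\zeta_N$ be the Fourier multiplier $\zeta(|p|/N)$. In the basis $(e_p)$, the operator $T_\xi$ only couples modes at distance $\sqrt\lambda$, and its entries are $O(|p|)$. So the commutators $[T_\xi,\zeta_N]$ are bounded uniformly in $N$ and annihilate all modes with $|p|\le N-\sqrt\lambda$. They therefore tend to zero strongly, and $\zeta_Nz\to z$ in the graph norm for every $z\in\operatorname{dom}T_\xi$.

Thus $T_\xi$ is the closure of its restriction to trigonometric polynomials. By definition it is also minus the adjoint of this restriction, so it is skew-adjoint. The claims on $L_\xi$ follow from $JL_\xi=-\lambda^{-1}JT_\xi J$. Finally, $\operatorname{Re}\kappa\cdot Q(z)=\operatorname{Re}\langle JL_\xi z,z\rangle=0$. ∎

We recall the invariant subspace theorem of Pontryagin [20]; see also Bognár [5, Chapter IX].

**Theorem 3.2 (Pontryagin).** *Let $J$ be a bounded, boundedly invertible, self-adjoint operator on a complex Hilbert space, assume that its positive spectral subspace has dimension $n\in\mathbb N$, and let $L$ be a densely defined operator such that $JL$ is skew-adjoint. Then there exists an $n$-dimensional subspace $Y\subseteq\operatorname{dom}L$ such that $LY\subseteq Y$ and $\langle Jz,z\rangle\ge0$ for all $z\in Y$.*

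### 3.2 Absence of neutral modes

For $k,q\in\Gamma$ we denote by $P_{q,k}$ the Fourier projection onto the modes in $q+\mathbb Zk$. It commutes with $J$, and with $L_\xi$ for all $\xi\in\operatorname{span}\{f_k,f_{-k}\}\cap K$. The next lemma rests on the identity behind the semicircle theorem of Howard [12].

**Lemma 3.3 (No neutral modes transverse to a plane wave).** *Assume Setting 2.1, let $k,q\in\Gamma$ satisfy $|k|^2=\lambda$ and $k\times q\neq0$, and let $\xi\in\operatorname{span}\{f_k,f_{-k}\}\setminus\{0\}$. Then $L_\xi$ has no eigenvector in $P_{q,k}V_{\mathbb C}$ with an eigenvalue in $i\mathbb R$.*

*Proof.* After a translation we may assume that $\xi=2a\sin(k\cdot x)$ with $a\ne0$. For $q_n=q+nk$ we then have

$$
\{\xi,e_{q_n}\}=ia\,(k\times q)\,(e_{q_{n+1}}+e_{q_{n-1}}).
$$

Moreover, $d_n:=|q_n|^2/\lambda=\alpha^2+(n+s)^2$, where $\alpha=|k\times q|/\lambda>0$ and $s=k\cdot q/\lambda$. On $\ell^2(\mathbb Z)$ let $(Sw)_n=w_{n-1}+w_{n+1}$ and $(Xw)_n=(n+s)w_n$.

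Let $z\in P_{q,k}V_{\mathbb C}$ satisfy $L_\xi z\in i\mathbb Rz$ and let $w_n=\widehat{Jz}(q_n)$. We apply $J$, whose multiplier at $q_n$ is $1/d_n-1$, to the eigenvalue equation. Since $J\Pi=J$, this gives a real number $\eta$ with $(1-1/d_n)(Sw)_n=\eta w_n$ for all $n\in\mathbb Z$. For $v=(S-\eta)w$ this reads $d_nv_n=(Sw)_n$. In particular $Xv\in\ell^2$ and

$$
\alpha^2\|v\|^2+\|Xv\|^2=\langle Sw,v\rangle. \tag{3.1}
$$

Next let $w'$ be a finitely supported sequence, let $F(y)=\sum_nw'_ne^{i(n+s)y}$, and let $U(y)=2\cos y-\eta$. Since $|F|^2$ is periodic, integration by parts gives

$$
\int_0^{2\pi}|(UF)'|^2\,dy=\int_0^{2\pi}\big(U^2|F'|^2-UU''|F|^2\big)\,dy\ge\int_0^{2\pi}2\cos y\;U|F|^2\,dy .
$$

By Parseval's identity this means that $\|X(S-\eta)w'\|^2\ge\langle Sw',(S-\eta)w'\rangle$.

We apply this to $w'=\zeta_Nw$, where $\zeta_N$ now multiplies by $\zeta(|n|/N)$. The operators $X[S,\zeta_N]$ are uniformly bounded and tend to zero strongly. Hence $X(S-\eta)\zeta_Nw=\zeta_NXv+X[S,\zeta_N]w\to Xv$, and we obtain $\|Xv\|^2\ge\langle Sw,v\rangle$. Together with (3.1) this forces $v=0$, and thus $Sw=0$. Since $S$ is injective on $\ell^2$ and $J$ is injective on $V_{\mathbb C}$, we conclude that $z=0$. ∎

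### 3.3 Instability in invariant subspaces

**Definition 3.4 (Admissible subspaces).** A closed subspace $M\subseteq V$ is *admissible* if $\Pi_+M\ne\{0\}$ and if the orthogonal projection of $V$ onto $M$ maps every eigenspace of $\Delta$ into itself and commutes on trigonometric polynomials with $T_\xi$ for all $\xi\in E$.

By (2.4), the map $\Pi_+$ is injective on every subspace on which $Q\ge0$. Consequently,

$$
\text{if }Y\subseteq V_{\mathbb C}\text{ is a subspace and }Q\ge0\text{ on }Y,\text{ then }\dim Y=\dim\Pi_+Y. \tag{3.2}
$$

**Proposition 3.5 (Instability on an open set).** *Assume Setting 2.1 and let $M$ be admissible. Then there exists a non-empty open set $O\subseteq E$ such that for every $\xi\in O$ the operator $L_\xi$ has an eigenvector in $M_{\mathbb C}$ with an eigenvalue in $\mathbb C\setminus i\mathbb R$.*

*Proof.* Let $n=\dim\Pi_+M$. Choose $\phi\in\Pi_+M$ and $q\in\Gamma$ with $\hat\phi(q)\ne0$. By (2.1) there is $k\in\mathcal Z$ with $k\times q\ne0$. We claim that a neighborhood of $f_k$ has the asserted property. Otherwise there are $\xi_l\in E$ with $\xi_l\to f_k$ such that all eigenvalues of $L_{\xi_l}$ in $M_{\mathbb C}$ lie in $i\mathbb R$.

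By admissibility and Lemma 3.1, the space $M_{\mathbb C}$ reduces $J$ and $T_{\xi_l}$. Theorem 3.2 therefore yields $n$-dimensional $L_{\xi_l}$-invariant subspaces $Y_l\subseteq M_{\mathbb C}$ on which $Q\ge0$. By (2.4), the map $\Pi_+\colon Y_l\to\Pi_+M_{\mathbb C}$ is bijective, and its inverse $I_l$ satisfies $\|I_l\|\le C$. We have

$$
L_{\xi_l}I_l=I_lA_l,\qquad\text{where }A_l=\Pi_+L_{\xi_l}I_l .
$$

The $n\times n$ matrices $A_l$ are bounded by (2.7), and their spectra lie in $i\mathbb R$. Along a subsequence, $A_l\to A$ and $I_l\to I$ weakly. The spectrum of $A$ lies in $i\mathbb R$, and $\Pi_+I$ is the identity. Passing to the limit in each Fourier coefficient gives $L_{f_k}I=IA$, and hence

$$
L_{f_k}P_{q,k}I=P_{q,k}IA .
$$

The range of $P_{q,k}I$ is non-trivial because $\widehat{I\phi}(q)=\hat\phi(q)\neq0$. It is finite-dimensional and invariant under $L_{f_k}$, and the characteristic polynomial of $A$ annihilates the restriction of $L_{f_k}$ to it. So it contains an eigenvector with an eigenvalue in $i\mathbb R$. This contradicts Lemma 3.3. ∎

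## 4 Non-existence of slow vectors in the cone

In this section we verify the assumption of Proposition 2.6 for large $R$ (Theorem 4.4). Proposition 3.5 alone does not suffice, since $L_\xi$ may also have neutral modes in $\mathcal C$, which a single direction could follow.

In Section 4.1 we therefore show that one slow vector generates a whole admissible subspace in which slow vectors are dense. This is a variant of the non-random filtration of Furstenberg & Kifer [8]. In Section 4.2 we follow a maximal $Q$-positive frame in this subspace. The use of volumes measured by a monotone quadratic form is in the spirit of Wojtkowski [21]. In Section 4.3 we let $R\to\infty$ and reach a contradiction. Bedrossian, Blumenthal & Punshon-Smith [2] use an inviscid rigidity argument of this type in finite dimensions, with compactness coming from hypoellipticity.

### 4.1 Construction of an admissible subspace

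**Lemma 4.1 (Slow vectors generate admissible subspaces).** *Assume Setting 2.1, let $\xi_0\in E$, and let $z_0\in\mathcal N_R(\xi_0)\cap\mathcal C$. Then there exist an admissible subspace $M$ and $\xi\in E$ such that $\mathcal N_R(\xi)\cap M$ is dense in $M$.*

*Proof.* Let $M$ be the closed linear span of all vectors $\Phi^\gamma_tz_0$, where $t>0$ and $\gamma\colon[0,t]\to E$ is bounded and measurable. Then $z_0\in M$, so $\Pi_+M\ne\{0\}$. Concatenating paths shows that every such $\Phi^\gamma_t$ maps $M$ into itself.

The choice $\gamma=0$ shows that $M$ reduces $e^{t\Delta}$. So the projection onto $M$ preserves the eigenspaces of $\Delta$. Let $\phi\in M$ and $\phi'\in V\cap M^\perp$ be trigonometric polynomials and let $\gamma\equiv\xi\in E$. Differentiating $\langle\Phi^\gamma_t\phi,\phi'\rangle=0$ at $t=0$ gives $\langle T_\xi J\phi,\phi'\rangle=0$. Since $J$ is a bijection of the trigonometric polynomials in $M$ and $T_\xi$ is skew-symmetric, $M$ is admissible.

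Now let $\xi_\cdot$ solve (2.6) with initial value $\xi_0$. The set $\{(\xi,z)\colon z\in\mathcal N_R(\xi)\}$ is Borel. By the Markov property, for each $t>0$ we have $\Phi^{\xi_\cdot}_tz_0\in\mathcal N_R(\xi_t)$ almost surely. The law of $\xi_t$ is equivalent to the Lebesgue measure on $E$. Conditioning on $\xi_t$, we find a single $\xi\in E$ with the following property: for all rational $t>0$, it holds that $\Phi^\gamma_tz_0\in\mathcal N_R(\xi)$ for almost every path $\gamma$ of the Ornstein-Uhlenbeck bridge from $\xi_0$ to $\xi$ on $[0,t]$.

The law of this bridge is equivalent to that of a non-degenerate Brownian bridge in $E$. Every set of full measure is thus dense among the continuous paths from $\xi_0$ to $\xi$, and hence dense in $L^2([0,t],E)$. The continuity of $\Phi^\gamma_tz_0$ in $\gamma$ and in $t$ now shows that $\mathcal N_R(\xi)\cap M$ is dense in $M$. ∎

### 4.2 Measures on frames

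For $n\in\mathbb N$ let

$$
\mathcal F_n=\{\Theta=(\theta_1,\dots,\theta_n)\in V^n\colon Q(\theta_i,\theta_j)=\delta_{ij}\},\qquad D(\Theta)=\sum_{i=1}^nD(\theta_i).
$$

Operators act on frames componentwise. By (2.4), the sublevel sets of $D$ in $\mathcal F_n$ are compact and $\|\Theta\|^2\le C\|\Pi_+\Theta\|^2$ on $\mathcal F_n$.

We denote by $\mathcal T_n$ the countable set of test functions

$$
\psi(\xi,\Theta)=\chi(\xi)\,g(\Theta),\qquad g(\Theta)=\frac{\sum_{i=1}^n|Q(\theta_i,\phi)|^2}{1+\varepsilon\|\Pi_+\Theta\|^2}.
$$

Here $\varepsilon>0$ is rational, $\phi\in V_{\mathbb C}$ is a trigonometric polynomial with coefficients in $\mathbb Q+i\mathbb Q$, and $\chi$ runs through a fixed countable subset of $C_c^\infty(K)$ which is dense in $C_0(K)$.

The function $g$ depends on finitely many Fourier coefficients and is bounded on $\mathcal F_n$. The quotient rule gives for $\Theta\in\mathcal F_n$ that

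$$
|g'(\Theta)h|\le C_\phi\,\frac{\|\Theta\|\,\|h\|_{-3}}{1+\varepsilon\|\Pi_+\Theta\|^2}, \tag{4.1}
$$

where $C_\phi$ does not depend on $\varepsilon$. In particular,

$$
(\mathcal A\psi)(\xi,\Theta):=\chi(\xi)\,g'(\Theta)L_\xi\Theta
$$

is bounded and continuous on $K\times\mathcal F_n$.

**Lemma 4.2 (Almost invariant measures on frames).** *Assume Setting 2.1, let $M$ be admissible, let $n=\dim\Pi_+M$, let $\xi\in E$, and assume that $\mathcal N_R(\xi)\cap M$ is dense in $M$. Then there exists a probability measure $\rho$ on $E\times(\mathcal F_n\cap M^n)$ with first marginal $\mu_{\rm lam}$ such that for all $\psi\in\mathcal T_n$ it holds that*

$$
\int D(\Theta)\,d\rho\le n(\lambda+1)\qquad\text{and}\qquad\Big|\int\mathcal A\psi\,d\rho\Big|\le\frac{C_\psi}R. \tag{4.2}
$$

*Proof.* The form $Q$ is positive definite on $\Pi_+M\subseteq M$. We approximate a basis of $\Pi_+M$ by slow vectors in $M$ and orthonormalize them with respect to $Q$. This gives $z_1,\dots,z_n\in\mathcal N_R(\xi)\cap M$ with $(z_1,\dots,z_n)\in\mathcal F_n$.

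Let $\xi_\cdot$ solve (2.6) with initial value $\xi$, let $y_i(t)=\Phi^{\xi_\cdot}_tz_i$, and let $G_t=(Q(y_i(t),y_j(t)))_{i,j}$. The projection onto $M$ commutes with the linearized equation, so $y_i(t)\in M$. By Lemma 2.2 and polarization, $G_t$ is positive definite and $\dot G_{ij}=2Q(\Delta y_i,y_j)$.

Let $a_t$ solve $\dot a=-\frac12G^{-1}\dot Ga$ with $a_0=\mathrm{Id}$, and put $\theta_i=\sum_ja_{ji}y_j$. Differentiation shows that $a^\top Ga=\mathrm{Id}$. Hence $\Theta_t\in\mathcal F_n\cap M^n$ and $G^{-1}=aa^\top$. It follows that

$$
\dot\theta_i=RL_{\xi_t}\theta_i+\Delta\theta_i-\sum_{j=1}^nQ(\Delta\theta_i,\theta_j)\,\theta_j \tag{4.3}
$$

and, by (2.5), that

$$
\tfrac d{dt}\log\det G_t=\operatorname{tr}(a^\top\dot Ga)=2\big(D(\Theta_t)-n\lambda\big).
$$

Lemma 2.2 gives $Q(y_i(t))\le e^{2\lambda}\int_t^{t+1}Q(y_i(s))ds$. As $z_i$ is slow, we get $\sup_te^{-t}Q(y_i(t))<\infty$ almost surely. Hadamard's inequality $\det G_t\le\prod_iQ(y_i(t))$ therefore implies that almost surely

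$$
\limsup_{t\to\infty}\frac1t\int_0^tD(\Theta_s)\,ds\le n(\lambda+1). \tag{4.4}
$$

Next, (2.4) yields $|Q(\Delta\theta_i,\theta_j)|\le CD(\Theta)$. Itô's formula, (4.1) and (4.3) thus show for $\psi\in\mathcal T_n$ that

$$
\psi(\xi_t,\Theta_t)-\psi(\xi,\Theta_0)=R\int_0^t(\mathcal A\psi)(\xi_s,\Theta_s)\,ds+\int_0^tu_s\,ds+N_t,
$$

where $|u_s|\le C_\psi(1+D(\Theta_s))$ and $N$ is a martingale with $\langle N\rangle_t\le C_\psi t$.

Fix a noise path for which (4.4) holds, for which $N_t/t\to0$ for all $\psi\in\mathcal T_n$, and for which $\frac1t\int_0^t\delta_{\xi_s}ds$ converges weakly to $\mu_{\rm lam}$. Almost every path has these properties. Along integer times $t\to\infty$, the measures $\frac1t\int_0^t\delta_{(\xi_s,\Theta_s)}ds$ are tight. Since $\psi$ is bounded and $\mathcal A\psi$ is bounded and continuous, every limit point satisfies (4.2). ∎

### 4.3 The inviscid limit

The next lemma describes the measures which arise from (4.2) as $R\to\infty$.

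**Lemma 4.3 (Invariant frames are orthogonal to hyperbolic modes).** *Assume Setting 2.1, let $\rho(d\xi,d\Theta)=\rho_\xi(d\Theta)\,\bar\rho(d\xi)$ be a probability measure on $K\times\mathcal F_n$, and assume that $\int D(\Theta)\,d\rho<\infty$ and that $\int\mathcal A\psi\,d\rho=0$ for all $\psi\in\mathcal T_n$. Then for $\bar\rho$-almost every $\xi$ and every eigenvector $z$ of $L_\xi$ with an eigenvalue $\kappa\notin i\mathbb R$ it holds that*

$$
Q(\theta_1,z)=\dots=Q(\theta_n,z)=0\qquad\text{for }\rho_\xi\text{-almost every }\Theta .
$$

*Proof.* By (4.1) we have $|\mathcal A\psi|\le C_{\chi,\phi}\|\Theta\|^2$, uniformly in $\varepsilon$. Dominated convergence as $\varepsilon\to0$ and (2.7) give

$$
\int\chi(\xi)\,\operatorname{Re}\sum_{i=1}^nQ(\theta_i,L_\xi\phi)\,\overline{Q(\theta_i,\phi)}\;d\rho=0 .
$$

The functions $\chi$ are dense in $C_0(K)$, and only countably many $\phi$ occur. So for $\bar\rho$-almost every $\xi$ we have $\int\|\Theta\|^2d\rho_\xi<\infty$ and, for all these $\phi$,

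$$
\int\operatorname{Re}\sum_{i=1}^nQ(\theta_i,L_\xi\phi)\,\overline{Q(\theta_i,\phi)}\;d\rho_\xi=0 .
$$

The left-hand side is continuous in $\phi$ for the graph norm of $L_\xi$. By Lemma 3.1 the identity extends to all $\phi\in\operatorname{dom}L_\xi$. For $\phi=z$ it reads $\operatorname{Re}\kappa\int\sum_i|Q(\theta_i,z)|^2d\rho_\xi=0$. ∎

**Theorem 4.4 (No slow vectors in the cone).** *Assume Setting 2.1. Then there exists $R_0\in(0,\infty)$ such that for all $R\ge R_0$ and all $\xi\in E$ it holds that $\mathcal N_R(\xi)\cap\mathcal C=\emptyset$.*

*Proof.* Suppose that the assertion fails along a sequence $R_l\to\infty$. Lemma 4.1 and Lemma 4.2 provide admissible subspaces $M_l$ and measures $\rho_l$ which satisfy (4.2). Passing to a subsequence, we may assume that $n=\dim\Pi_+M_l$ does not depend on $l$.

Let $P_l$ be the orthogonal projection onto $M_l$. The eigenspaces of $\Delta$ are finite-dimensional. By a diagonal argument we may therefore assume that $P_l$ converges on each of them. The limit $P$ is the orthogonal projection onto a subspace $M$, and $\|P_l-P\|_{H_1\to H}\to0$. The conditions of Definition 3.4 pass to the limit, so $M$ is admissible and $\dim\Pi_+M=n$.

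By (4.2) we may also assume that $\rho_l$ converges weakly to a measure $\rho$ on $E\times\mathcal F_n$. This measure has first marginal $\mu_{\rm lam}$ and satisfies the assumptions of Lemma 4.3. Moreover,

$$
\int\|(1-P)\Theta\|^2d\rho_l=\int\|(P_l-P)\Theta\|^2d\rho_l\to0,
$$

so $\rho$ is concentrated on $E\times(\mathcal F_n\cap M^n)$.

The open set $O$ of Proposition 3.5 has positive $\mu_{\rm lam}$-measure. Hence Lemma 4.3 yields $\xi\in O$, an eigenvector $z\in M_{\mathbb C}$ of $L_\xi$ with an eigenvalue off $i\mathbb R$, and a frame $\Theta\in\mathcal F_n\cap M^n$ such that $Q(\theta_i,z)=0$ for all $i$. Lemma 3.1 gives $Q(z)=0$. The vectors $z,\theta_1,\dots,\theta_n$ are thus linearly independent, and $Q\ge0$ on their complex span. By (3.2) this implies $n+1\le\dim\Pi_+M=n$. This contradiction proves Theorem 4.4. ∎

## 5 Application

We now combine Proposition 2.6 and Theorem 4.4. Section 5.1 contains the classification of monochromatic noises, and Section 5.2 contains the bound which is uniform in the viscosity.

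### 5.1 Uniqueness and non-uniqueness of invariant measures

**Corollary 5.1 (Classification).** *Let $\lambda$, $\mathcal Z$, $(\sigma_k)$ be as in Theorem 1.1. Then the following holds for (2.2) on $H$.*

*(i) If $\lambda=1$, then for every $R>0$ the only invariant measure is $\mu_{\rm lam}$.*

*(ii) If $\lambda>1$, then for all large $R$ there exists an ergodic invariant measure which is concentrated on $\{Q>0\}$, whereas $\mu_{\rm lam}(Q=0)=1$.*

*(iii) If $\lambda>1$ and $\mathcal Z=\{k\}$, then for all large $R$ there exist uncountably many ergodic invariant measures.*

*Proof.* (i) Take $\Gamma=\mathbb Z^2$. Since $\Pi_+=0$, Lemma 2.2 and (2.4) give

$$
c\|\Pi\omega_t\|^2\le-Q(\omega_t)\le-e^{-2t}Q(\omega_0).
$$

So every invariant measure is concentrated on $K$, where (2.2) reduces to (2.6).

(ii) If $\mathcal Z$ contains two non-parallel vectors, then $\Gamma=\mathbb Z^2$ satisfies (2.1), and we put $q_0=(1,0)$. Otherwise $\mathcal Z\subseteq\{k,-k\}$ for some $k$. In that case we choose $q_0\in\{(1,0),(0,1)\}$ with $k\times q_0\ne0$ and put $\Gamma=\mathbb Zk+\mathbb Zq_0$. Every element of this group which is parallel to $k$ is an integer multiple of $k$, so (2.1) holds again.

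In both cases $\omega_0=\cos(q_0\cdot x)$ lies in $\mathcal C$. For $R\ge R_0$, Theorem 4.4 and Proposition 2.6 give an invariant measure which is concentrated on $\mathcal C$. Almost all of its ergodic components are concentrated on $\mathcal C$ as well.

(iii) A translation turns $\sin(k\cdot x)$ into $\cos(k\cdot x)$, so we may assume that $f_k=\cos(k\cdot x)$. We keep $\Gamma$ and $\omega_0$ from (ii). For $s\in[0,1/\lambda]$ let

$$
\mathcal C_s=\{\omega\in\mathcal C\colon\omega(sk^\perp+\cdot)\text{ is even}\}.
$$

Equation (2.2) preserves evenness and $\omega_0$ is even. So the construction in (ii) yields an ergodic invariant measure on $\mathcal C_0$. Translation by $sk^\perp$ fixes the noise and maps this measure to an ergodic invariant measure on $\mathcal C_s$.

It remains to show that the sets $\mathcal C_s$ are pairwise disjoint. A function $\omega\in\mathcal C_s\cap\mathcal C_{s'}$ has the period $2(s-s')k^\perp$. Since $Q(\omega)>0$, there is $q\in\Gamma$ with $0<|q|^2<\lambda$ and $\hat\omega(q)\ne0$. Hence $(s-s')\,k\times q\in\pi\mathbb Z$. As $0<|k\times q|<\lambda$, this forces $s=s'$. ∎

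### 5.2 Transfer of energy to large scales

The last corollary shows that, for shear forcing, the new invariant measures stay away from the laminar measure in the inviscid limit.

**Corollary 5.2 (A fixed fraction of the energy lies above the forcing scale).** *Let $j,m\in\mathbb N$ satisfy $m/2<j<m$, let $k=(0,m)$, let $\emptyset\neq\mathcal Z\subseteq\{k,-k\}$, and let $\Gamma=j\mathbb Z\times m\mathbb Z$. Then there exists $c_j>0$ such that for all large $R$ there is an ergodic invariant measure of (2.2) which is concentrated on $\mathcal C$, and every invariant measure $\mu$ which is concentrated on $\mathcal C$ satisfies*

$$
\int|\hat\omega(j,0)|^2\,d\mu\ge c_j\int\|\omega\|^2\,d\mu .
$$

*Proof.* Put $q=(j,0)$. The only non-zero points of $\Gamma$ in the closed disc of radius $m$ are $\pm q$ and $\pm k$. Hence (2.1) holds, $K=\operatorname{span}\{f_k,f_{-k}\}$, and $\cos(q\cdot x)\in\mathcal C$. Existence follows as in Corollary 5.1.

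On $H_\Gamma$ we have $Q(\omega)\le6|\hat\omega(q)|^2$. In view of (F2), it therefore suffices to exclude a sequence $R_l\to\infty$ with invariant measures $\mu_l$ on $\mathcal C$ such that $\int Q\,d\mu_l\to0$. Suppose that such a sequence exists. Taking expectations in Lemma 2.2 and using (2.4), we get

$$
\int\|\Pi\omega\|^2d\mu_l\le C\int D(\omega)\,d\mu_l=C\lambda\int Q\,d\mu_l\to0. \tag{5.1}
$$

Write $\omega=\xi+r\theta$ as in Section 2.3 and let $\rho_l$ be the law of $(\xi,\theta)\in K\times\mathcal F_1$ under $\mu_l$. Lemma 2.3 gives $\int D(\theta)\,d\rho_l=\lambda$. By this and (F2), a subsequence of $(\rho_l)$ converges weakly to a measure $\rho$ with $\int D\,d\rho\le\lambda$. By (F2) and (5.1) we also have $\int\|\xi\|^2d\rho=b/(2\lambda)$. In particular $\rho(\xi\ne0)>0$.

By (2.2), (2.5), (2.8) and (2.9), the stationary processes satisfy

$$
\begin{aligned}
\dot\theta&=R_lL_\xi\theta+R_l\,\Pi B(\Pi\omega,\theta)+\Delta\theta-Q(\Delta\theta,\theta)\,\theta,\\
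d\xi&=\big(-\lambda\xi+R_l(1-\Pi)B(\omega,\omega)\big)\,dt+dW .
\end{aligned}
$$

Since $B(\xi,\xi)=0$, (2.3) gives $\|(1-\Pi)B(\omega,\omega)\|\le C(\|\xi\|+\|\Pi\omega\|)\|\Pi\omega\|$. We apply Itô's formula to $\psi\in\mathcal T_1$, take expectations, and divide by $R_l$. Using (2.3), (4.1) and (5.1), we find

$$
\Big|\int\mathcal A\psi\,d\rho_l\Big|\le\frac{C_\psi}{R_l}+C_\psi\int\big(\|\Pi\omega\|+\|\Pi\omega\|^2\big)\,d\mu_l\to0 .
$$

Thus Lemma 4.3 applies to $\rho$ with $n=1$.

On $P_{q,k}V_{\mathbb C}$, the positive spectral subspace of $J$ is spanned by $e_q$. For every $\xi\in K\setminus\{0\}$, Theorem 3.2 hence provides an eigenvector $z\in P_{q,k}V_{\mathbb C}$ of $L_\xi$. Its eigenvalue lies off $i\mathbb R$ by Lemma 3.3, and $Q(z)=0$ by Lemma 3.1. Since $\rho(\xi\ne0)>0$, Lemma 4.3 yields such an eigenvector $z$ together with $\theta\in\mathcal F_1$ such that

$$
Q(P_{q,k}\theta,z)=Q(\theta,z)=0 .
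$$

As $\theta$ is real and $Q\le0$ on the modes outside $\pm q+\mathbb Zk$, we have $1=Q(\theta)\le2Q(P_{q,k}\theta)$. So $z$ and $P_{q,k}\theta$ span a two-dimensional subspace of $P_{q,k}V_{\mathbb C}$ on which $Q\ge0$. Its image under $\Pi_+$ lies in $\mathbb Ce_q$. This contradicts (3.2) and proves Corollary 5.2. ∎
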